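\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BG}{\mathbb G}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\od}{\,\mathrm d}
\newcommand{\hf}{\tfrac12}
\newcommand{\git}{/\!\!/}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Open orbit integrals]{Open orbit integrals and modifying factors for transversal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a local field of characteristic zero, and let $H$ be a subgroup with a free open orbit on the flag variety. Under a non-degeneracy condition, we find the exact poles and the functional equations of the open orbit integral on all principal series, with arbitrary ramification. This gives a general formula for modifying factors. It covers periods with no Whittaker unfolding, such as the one attached to the exterior cube of $\GL_6$. When $H$ is reductive and the field is archimedean, we deduce that the Ichino--Ikeda integral of the spherical function is a constant multiple of the expected quotient of $L$-factors.
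\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Jiang, Liu, Sun and Tian \cite{JLST} prove that, on principal series, the Jacquet--Shalika integral \cite{JS90} differs from an open orbit integral by a product of Tate $\gamma$-factors, called the modifying factor. Such factors are the local input for period relations and for $p$-adic $L$-functions. They have been found one family at a time (see \cite{LLSS23, JLST, BF}), and the proofs in \cite{LLSS23, JLST} use Godement sections, which are special to general linear groups. In this paper we prove a single theorem that produces these factors for all split groups, without any classification.

\subsection{Transversal pairs}

Let $k$ be a local field of characteristic zero, with normalized absolute value $|\cdot|$ and a nontrivial unitary additive character $\psi$. Let $G$ be a split connected reductive group over $k$. We use the following notation:
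\begin{itemize}
\item $B=TN$ is a Borel subgroup, $\overline N$ is opposite to $N$, and $\CB:=B\backslash G$;
\item $W$ is the Weyl group, with longest element $w_0$;
\item $X^*$ and $X_*$ are the character and cocharacter lattices of $T=B/N$;
\item for a simple root $\alpha$, $s_\alpha$ is the reflection and $P_\alpha\supset B$ is the parabolic subgroup of semisimple rank one, with Levi quotient $M_\alpha$.
\end{itemize}

Let $H\subset G$ be an algebraic subgroup and $\ell:H\to\BG_a$ a homomorphism, both defined over $k$. Put $H_\alpha:=H\cap P_\alpha$. We call $(H,\ell)$ a \emph{transversal pair} if the following hold over $\bar k$.
\begin{itemize}
\item[(T1)] $B\cap H$ is trivial and $BH$ is open in $G$.
\item[(T2)] Every algebraic character of $H$ has a positive power that extends to $G$.
\item[(T3)] If $\alpha$ is simple and $H_\alpha$ is unipotent, then $\ell$ is nontrivial on $H_\alpha$.
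\end{itemize}
By (T1), $H$ is isomorphic to an open subset $\CO\subset\CB$, and each $H_\alpha$ is connected of dimension one. We say that $\alpha$ is \emph{toric} if $H_\alpha$ is a torus. If all characters of $H$ are defined over $k$, then (T2) can always be arranged: replace $G$ by $G\times\BG_m^r$ and embed $H$ by a basis of its characters. The new factors carry the complex variable and the twisting characters of a zeta integral.

As $\CO$ is affine, the irreducible components of $\CB\setminus\CO$ are divisors, called the \emph{colors}. For $\lambda\in X^*$, define a rational function on $G$ by
\[
F_\lambda(bh):=\lambda(b)^{-1},\qquad b\in B,\ h\in H.
\]
For a color $D$, let $\theta_D\in X_*$ be such that $F_\lambda$ has order $\langle\lambda,\theta_D\rangle$ along the preimage of $D$. Let $\CC\subset X_*\otimes\BR$ be the cone generated by all the $\theta_D$. If $\alpha$ is toric, exactly two colors meet $\CB_\alpha:=B\backslash P_\alpha H$. We label them $D_\alpha$ and $D'_\alpha$ in either order, and write $\theta_\alpha$ and $\theta'_\alpha$ for their cocharacters. Put
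\[
\Theta:=\bigcup_{\alpha\ \mathrm{toric}}W\cdot\{\theta_\alpha,\theta'_\alpha\},\qquad \Theta^+:=\Theta\cap\CC.
\]
For the Jacquet--Shalika integral, $\Theta$ consists of the weights of $\wedge^2$ and of its dual. For the Ginzburg--Rallis period, it consists of the weights of $\wedge^3\BC^6$ (see Section \ref{sec:ex}).

\subsection{Open orbit integrals}

Let $\widehat T$ be the complex manifold of all continuous characters $\chi:T(k)\to\BC^\times$, and let $I(\chi)$ be the normalized smooth principal series. For $\theta\in X_*$, put $\chi_\theta:=\chi\circ\theta$, and define $\Re(\chi_\theta)\in\BR$ by $|\chi_\theta|=|\cdot|^{\Re(\chi_\theta)}$. Holomorphy in $\chi$ always refers to the compact picture. We write $\oL$, $\varepsilon$ and $\gamma$ for the local factors of Tate, and recall that
\begin{equation}\label{tate}
\gamma(\hf,\omega,\psi)\,\gamma(\hf,\omega^{-1},\overline\psi)=1,\qquad
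\gamma(s,\omega,\overline\psi)=\omega(-1)\,\gamma(s,\omega,\psi).
\end{equation}

Let $\delta_H(h):=|\det(\mathrm{Ad}(h)|_{\mathrm{Lie}\,H})|$ and $\varphi(h):=\psi(\ell(h))\,\delta_H(h)^{1/2}$. Fix a right Haar measure on $H(k)$ and a Haar measure on $\overline N(k)$ that give the same density at the base point of $\CB(k)$. The invariant pairing of $I(\chi)$ with $I(\chi^{-1})$ is then
\begin{equation}\label{pair}
\langle f,f'\rangle=\int_{\overline N(k)}f(u)f'(u)\od u=\int_{H(k)}f(h)f'(h)\od h .
\end{equation}
The \emph{open orbit integral} is
\begin{equation}\label{open}
\Lambda_\chi(f):=\int_{H(k)}f(h)\,\varphi(h)^{-1}\od h,\qquad f\in I(\chi).
\end{equation}
When it converges, it defines an element of $\mathrm{Hom}_{H(k)}(I(\chi),\varphi)$.

In Section \ref{sec:geo} we attach to $(H,\ell)$, and to the labelling of the colors, a choice of $T\subset B$ and of root homomorphisms $x_{-\alpha}:\BG_a\to\overline N$. We call this the \emph{adapted pinning}. The group $\overline N$, with the homomorphism $x_{-\alpha}(y)\mapsto y$, is itself a transversal pair, and its open orbit integral is the Jacquet integral $J_\chi$. For $w\in W$, let
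\[
R_w:I(\chi)\to I(w\chi)
\]
be the meromorphic intertwining operator normalized by $J_{w\chi}\circ R_w=J_\chi$.

\subsection{Basic properties of open orbit integrals}

The following is the main result of the paper.

\begin{thm}\label{main}
Let $(H,\ell)$ be a transversal pair in a split group over any local field of characteristic zero.
\begin{enumerate}
\item The set $\Theta$ is the disjoint union of $\Theta^+$ and $-\Theta^+$.

\item The integral \eqref{open} converges absolutely when $\Re(\chi_{\theta_D})$ is large for all colors $D$. The normalized functional
\[
\Lambda^\circ_\chi:=\frac{\Lambda_\chi}{\prod_{\theta\in\Theta^+}\oL(\hf,\chi_\theta)}
\]
extends holomorphically to $\widehat T$, and its zero set has codimension at least two.

\item For each simple root $\alpha$,
\begin{equation}\label{FE}
\Lambda_{s_\alpha\chi}\circ R_{s_\alpha}=
\begin{cases}
\gamma(\hf,\chi_{\theta_\alpha},\psi)\,\gamma(\hf,\chi_{\theta'_\alpha},\overline\psi)\cdot\Lambda_\chi,&\text{if $\alpha$ is toric},\\
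\Lambda_\chi,&\text{otherwise}.
\end{cases}
\end{equation}
For each $w\in W$ there is $t_w\in T(k)$ with $t_w^2=1$, independent of $\chi$, such that
\begin{equation}\label{FEw}
\Lambda_{w\chi}\circ R_w=\chi(t_w)\prod_{\theta\in\Theta^+,\ w\theta\notin\Theta^+}\gamma(\hf,\chi_\theta,\psi)\cdot\Lambda_\chi .
\end{equation}

\item If $\ell=0$, then \eqref{open} converges absolutely as soon as $\Re(\chi_\theta)>-\frac12$ for all $\theta\in\Theta^+$.
\end{enumerate}
\end{thm}

\begin{rmk}
The reduction to rank one goes back to Jacquet, to Casselman and Shalika \cite{CS80}, and to Kato, Murase and Sugano \cite{KMS03}. The closest general work is that of Sakellaridis \cite{Sa13}. For unramified characters of $p$-adic groups he obtains the functional equations on a larger class of spherical varieties, and the set $\Theta$ comes from his paper. Its combinatorics is developed in \cite{SW22}, and many examples are computed in \cite{WZ23}. Meromorphic continuation by itself is also known in great generality (see for instance \cite{GSS15}).

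The new point here is the determination of the exact denominator, uniformly for ramified characters and archimedean fields. Earlier results of this precision concern particular families: trilinear forms \cite{CO11}, Rankin--Selberg convolutions \cite{LLSS23, DF24}, and the integrals of \cite{JLST, BF}.
\end{rmk}

\subsection{Modifying factors}

Zeta integrals correspond to the case in which $\Theta$ splits into two $W$-stable halves.

\begin{thm}\label{polar}
Suppose that $\Theta=\Theta_1\sqcup(-\Theta_1)$ with $\Theta_1$ stable under $W$, and label the colors so that $\theta_\alpha\in\Theta_1$ for all toric $\alpha$. Define $\oZ_\chi$ by
\begin{equation}\label{mod}
\Lambda_\chi=\prod_{\theta\in\Theta_1\setminus\Theta^+}\gamma(\hf,\chi_\theta,\psi)\cdot\oZ_\chi .
\end{equation}
Then $\oZ_{w\chi}\circ R_w=\oZ_\chi$ for all $w\in W$. Moreover, $\oZ_\chi/\prod_{\theta\in\Theta_1}\oL(\hf,\chi_\theta)$ is holomorphic on $\widehat T$, and its zero set has codimension at least two.
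\end{thm}

Thus, for general $\chi$, the functional $\oZ_\chi$ depends only on the Whittaker model of $I(\chi)$. For the Shalika subgroup, the product in \eqref{mod} is the modifying factor of \cite{JLST}.

Periods that represent central values usually admit no such splitting and no Whittaker unfolding. Their local factor is the Ichino--Ikeda integral \cite{II10}
\begin{equation}\label{II}
\int_{H(k)}\langle h\cdot f,f'\rangle\,\varphi(h)^{-1}\od h,\qquad f\in I(\chi),\ f'\in I(\chi^{-1}).
\end{equation}
Write $\overline\Lambda$ and $\overline R$ for the objects defined with $\overline\psi$ in place of $\psi$, and put
\[
\CP_\chi(f,f'):=\Lambda_\chi(f)\,\overline\Lambda_{\chi^{-1}}(f').
\]

When $k$ is non-archimedean, let $\overline N_0\subset\overline N(k)$ be a compact open subgroup. Let $e_\chi\in I(\chi)$ be the vector supported on $B(k)\overline N_0$ and equal to $\mathrm{vol}(\overline N_0)^{-1}$ on $\overline N_0$. If $t\in T(k)$ and $t\overline N_0t^{-1}\subset\overline N_0$, then the $\overline N_0$-average of $t\cdot e_\chi$ is $\chi\delta_B^{-1/2}(t)\,e_\chi$. So $e_\chi$ is the $U_p$-eigenvector of the refinement $\chi$, which is the vector used in $p$-adic interpolation. The matching refinement of the contragredient is $\chi^*:=w_0\chi^{-1}$, with eigenvector $e_\chi^\vee:=\overline R_{w_0}e_{\chi^*}\in I(\chi^{-1})$.

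\begin{thm}\label{CPR}
\begin{enumerate}
\item The integral \eqref{II} converges absolutely and equals $\CP_\chi(f,f')$ in each of the following cases:
\begin{itemize}
\item[(a)] $f$ and $f'$ have compact support in $\CO(k)$;
\item[(b)] $\ell=0$ and $|\Re(\chi_\theta)|<\frac12$ for all $\theta\in\Theta$.
\end{itemize}
For $\chi$ outside a countable union of hypersurfaces, $\CP_\chi$ is the only continuous $(\varphi,\overline\varphi)$-equivariant bilinear form that agrees with \eqref{II} in case {\rm (a)}.

\item Let $k$ be non-archimedean. There is $t\in T(k)$ with $t^2=1$ such that, on each connected component of $\widehat T$ and for all sufficiently small $\overline N_0$,
\[
\CP_\chi(e_\chi,e_\chi^\vee)=\chi(t)\prod_{\theta\in\Theta^+\cap(-w_0\Theta^+)}\gamma(\hf,\chi_\theta,\psi).
\]
If $-w_0\Theta^+=\Theta^+$, which holds whenever $H$ is reductive, then
\begin{equation}\label{cpr}
\frac{\CP_\chi(e_\chi,e_\chi^\vee)}{\prod_{\theta\in\Theta}\oL(\hf,\chi_\theta)}
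=\chi(t)\prod_{\theta\in\Theta^+}\frac{\varepsilon(\hf,\chi_\theta,\psi)}{\oL(\hf,\chi_\theta)^2}.
\end{equation}
\end{enumerate}
\end{thm}

Up to sign, \eqref{cpr} has the form that Coates and Perrin-Riou \cite{CPR89} prescribe at a central point. It is the inverse of the $\gamma$-factor of the half $-\Theta^+$, divided by the full $L$-factor.

\subsection{Spherical vectors at archimedean places}

Knowing the exact denominator allows us to evaluate the archimedean integrals without computing them.

\begin{thm}\label{sph}
Suppose that $k=\BR$ or $\BC$, and that $(H,0)$ is a transversal pair with $H$ reductive. Let $K$ be a maximal compact subgroup of $G(k)$ whose Cartan involution preserves $H(k)$. For unramified $\chi$, let $\omega_\chi$ be the $K$-spherical function of $I(\chi)$. Then there is a constant $c>0$ such that
\[
\int_{H(k)}\omega_\chi(h)\od h=c\cdot\frac{\prod_{\theta\in\Theta}\oL(\hf,\chi_\theta)}{\prod_{\beta}\oL(1,\chi_{\beta^\vee})}
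\]
whenever $|\Re(\chi_\theta)|<\frac12$ for all $\theta\in\Theta$. Here $\beta$ runs over all roots of $G$.
\end{thm}

This is the archimedean counterpart of the unramified $p$-adic formulas in \cite{II10, Sa13, WZ23}. For $\GL_{n+1}\times\GL_n$ it is a form of Stade's formula \cite{St01}.

\begin{rmk}
The problems behind this subject are global: the algebraicity and the $p$-adic interpolation of critical values. We do not solve them. Our results supply the local factors, and only for split groups and principal series. For the Jacquet--Shalika $\varepsilon$-factors of general $p$-adic generic representations, see \cite{R26}.
\end{rmk}

\section{Some properties of transversal pairs}\label{sec:geo}

In this section we work over $\bar k$ unless stated otherwise. The first two lemmas are close to standard facts about colors (see \cite{Lu97}). The third uses the method of raising orbits by simple roots, as in \cite{Kn95}.

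\subsection{The adapted pinning}

Let $\alpha$ be a simple root. The group $H_\alpha$ has positive dimension and acts on the projective line $B\backslash P_\alpha$, with trivial stabilizer at the base point. It is therefore isomorphic to an open subset of this line. So it is either $\BG_a$, with one fixed point, or $\BG_m$, with two. Moreover
\[
\CB_\alpha=(B\backslash P_\alpha)\times^{H_\alpha}H .
\]
Hence $\CB_\alpha\setminus\CO$ is a disjoint union of smooth irreducible divisors, one for each fixed point.

A choice of $T$ and $x_{-\alpha}$ gives a coordinate $y\mapsto Bx_{-\alpha}(y)$ on $B\backslash P_\alpha$. By conjugating $T$ under $N$, we can move the point $y=\infty$ to any point other than the base point, independently for all $\alpha$. We can also rescale each $x_{-\alpha}$. The \emph{adapted pinning} is any choice with the following properties.
\begin{itemize}
\item If $\alpha$ is toric, then $D_\alpha$ corresponds to $y=1$ and $D'_\alpha$ to $y=\infty$.
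\item If $\alpha$ is not toric, then the fixed point is $y=\infty$, so that $H_\alpha$ maps isomorphically onto $x_{-\alpha}(\BG_a)\subset M_\alpha$. Moreover $\ell$ corresponds to $y$, which is possible by (T3).
\end{itemize}

\begin{lem}\label{rank1}
If $\alpha$ is toric, then
\[
\langle\alpha,\theta_\alpha\rangle=1,\qquad \theta'_\alpha=\alpha^\vee-\theta_\alpha=-s_\alpha\theta_\alpha,
\]
and the image of $H_\alpha$ in $M_\alpha$ is parametrized by $t\mapsto\theta_\alpha(t)\,x_{-\alpha}(1-t)$. If $\alpha$ is not toric, the color $D$ meeting $\CB_\alpha$ has $\theta_D=\alpha^\vee$. Every color meets some $\CB_\alpha$.
\end{lem}

\begin{proof}
For a suitable representative $\dot s_\alpha$ of $s_\alpha$,
\begin{equation}\label{infty}
x_{-\alpha}(y)\in N\,\alpha^\vee(y^{-1})\,\dot s_\alpha\,x_\alpha(y^{-1}).
\end{equation}
In the toric case, $H_\alpha$ acts faithfully on the line and fixes $1$ and $\infty$. Its image therefore consists of the elements
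\[
x_{-\alpha}(-1)\,\mu(t)\,x_{-\alpha}(1)=\mu(t)\,x_{-\alpha}(1-t)
\]
for some $\mu\in X_*$ with $\langle\alpha,\mu\rangle=1$. Hence $F_\lambda(x_{-\alpha}(1-t))=t^{\langle\lambda,\mu\rangle}$. This gives $\theta_\alpha=\mu$, and \eqref{infty} gives $\theta'_\alpha=\alpha^\vee-\mu$. In the other case $F_\lambda(x_{-\alpha}(y))=1$, and \eqref{infty} gives $\theta_D=\alpha^\vee$.

If a color misses $\CB_\alpha$, then its preimage in $G$ is a component of $G\setminus P_\alpha H$, and so is stable under $P_\alpha$. This cannot happen for all $\alpha$.
\end{proof}

\subsection{The cone of colors}

\begin{lem}\label{colors}
\begin{enumerate}
\item The vectors $\theta_D$ are linearly independent.
\item We have $\Theta=-\Theta$. Every element of $\Theta$ is primitive in $X_*$, and none is proportional to a coroot.
\item The tori $H_\alpha$ are split over $k$. Hence the adapted pinning can be chosen over $k$.
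\item If $H$ is reductive, then $-w_0\CC=\CC$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $\mathrm{Pic}(G)$ is finite, a positive multiple of the preimage of a color $D$ is the divisor of a regular function $F$ on $G$. The function $F(bgh)/F(g)$ is invertible on the connected group $B\times H\times G$ and equals $1$ when $b=h=1$. By Rosenlicht's lemma it is a character of $B\times H$. By (T2), after raising $F$ to a power and dividing by a character of $G$, we get a scalar multiple of some $F_\lambda$. This $\lambda$ is positive on $\theta_D$ and zero on the cocharacters of the other colors.

(2) The first two assertions follow from Lemma \ref{rank1}. That lemma also writes each simple coroot $\beta^\vee$ as the sum of the cocharacters of two distinct colors if $\beta$ is toric, and as the cocharacter of one color otherwise. Suppose that a positive coroot were proportional to $\theta_\alpha$. By (1), we would then have $\theta_\alpha=\beta^\vee$ for a non-toric simple root $\beta$. This is impossible, since $\langle\alpha,\beta^\vee\rangle\le0$. The same applies to $\theta'_\alpha$.

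(3) The $P_\alpha$-conjugacy class of a generator of $X_*(H_\alpha)$ meets $X_*$ in $\{\theta_\alpha,s_\alpha\theta_\alpha\}$. This class is Galois stable, because $T$ is split. If $H_\alpha$ were not split, it would follow that $-\theta_\alpha=s_\alpha\theta_\alpha$. Then $\theta_\alpha=\theta'_\alpha$, contrary to (1).

(4) The highest weights in $\bar k[G/H]$ are the $\lambda$ for which $F_\lambda$ is regular, that is, the lattice points of the dual cone $\CC^*$. When $H$ is reductive, a representation has an $H$-fixed vector if and only if its dual does. So $-w_0\CC^*=\CC^*$.
\end{proof}

\subsection{The boundary orbits}

Since $H$ is spherical, it has finitely many orbits on $\CB$. For $x=Bg\in\CB$, let $S_x$ be the identity component of the stabilizer $H\cap g^{-1}Bg$. Let $T_x\subset T$ be its image under $s\mapsto gsg^{-1}\bmod N$.

\begin{lem}\label{bdry}
If $x\notin\CO$ and $\ell$ is trivial on $S_x$, then $T_x\supset\theta(\BG_m)$ for some $\theta\in\Theta$.
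\end{lem}

\begin{proof}
We use induction on the codimension of $xH$. The preimage in $G$ of the closure of $xH$ is a proper subset, so it is not stable under some $P_\alpha$. The line $L:=B\backslash P_\alpha g$ is then not contained in that closure.

The group $S:=H\cap g^{-1}P_\alpha g$ has finitely many orbits on $L$, and $x$ is not in the open one. Hence $S^\circ=S_x$. Take $x'$ in the open $S$-orbit on $L$. Then $S_{x'}$ has codimension one in $S_x$, and $\ell$ is trivial on it.

If $x'\in\CO$, we may translate by $H$ and assume that $x'$ is the base point. Then $S=H_\alpha$, and $\alpha$ is toric by (T3). So $T_x$ is the image of $\theta_\alpha$ or of $s_\alpha\theta_\alpha$.

If $x'\notin\CO$, then by induction $S_{x'}$ has a cocharacter $\nu$ whose image in $T_{x'}$ is some $\theta\in\Theta$. The images of $\nu$ in $T_{x'}$ and in $T_x$ are both $P_\alpha$-conjugate to $g\nu g^{-1}$. So the latter is $\theta$ or $s_\alpha\theta$.
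\end{proof}

\section{Some properties of open orbit integrals}

\subsection{Convergence and meromorphic continuation}

View $\ell$ as a function on $\CO$. By Hironaka's theorem there is a smooth $k$-variety $Y$ and a proper morphism $\rho:Y\to\CB$ such that:
\begin{itemize}
\item $\rho$ is birational, and an isomorphism over $\CO$;
\item $Y\setminus\CO$ is a divisor with simple normal crossings;
\item $\ell$ extends to a morphism $Y\to\mathbb P^1$.
\end{itemize}
For a component $E$ of $Y\setminus\CO$, put
\begin{equation}\label{vE}
v_E:=\sum_D\mathrm{mult}_E(\rho^*D)\,\theta_D\ \in\ \CC\setminus\{0\}.
\end{equation}

\begin{prp}\label{cont}
The integral \eqref{open} converges absolutely when all $\Re(\chi_{\theta_D})$ are large. There are real numbers $c_E$ such that
$\Lambda_\chi/\prod_E\oL(c_E,\chi_{v_E})$ extends to a holomorphic family of continuous functionals on $\widehat T$.
\end{prp}

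\begin{proof}
Use a partition of unity on the compact manifold $Y(k)$. Near a given point, take coordinates $x_i$ in which the boundary components are $E_i=\{x_i=0\}$ for $i\le a$. Let $g(x)\in G$ be an algebraic local lift of $\rho(x)$, and write $g(x)=b(x)h(x)$ over $\CO$.

The function $F_\lambda(g(x))$ has order $\langle\lambda,v_{E_i}\rangle$ along $E_i$. So $b(x)^{-1}\bmod N$ equals $\prod_iv_{E_i}(x_i)$ times a regular $T$-valued function. Both $\delta_H$ and $\od h$ are absolute values of algebraic objects without zeros or poles on $\CO$. The local integral therefore has the form
\begin{equation}\label{local}
\int\phi(x,\chi)\,\psi(-\ell(x))\prod_{i\le a}\chi_{v_{E_i}}(x_i)\,|x_i|^{c_{E_i}-1}\od x .
\end{equation}
Here $c_E$ depends only on $E$. The function $\phi$ is smooth and compactly supported in $x$, holomorphic in $\chi$, and continuous and linear in $f$. This proves the convergence.

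If $\ell$ is finite at the given point, then \eqref{local} is a Tate integral in several variables, and the assertion follows. Otherwise $1/\ell$ is a unit times a nonconstant monomial $x^m=\prod_{i\le a}x_i^{m_i}$. Choose $j$ with $m_j>0$. After multiplying $x_j$ by an analytic unit, we may assume that $\ell=ux^{-m}$ with $u$ constant.

Let $k$ be non-archimedean, and fix a component of $\widehat T$. The factors of \eqref{local} other than $\psi(-\ell)$ are invariant under multiplying $x_j$ by a small open subgroup of the units. Averaging over this subgroup shows that the region where $|x^m|$ is small contributes zero. On the remaining region $\psi(-\ell)$ is smooth, and we have a Tate integral again.

Let $k$ be archimedean. Then $\psi(-\ell)$ is a constant multiple of $x^m\,x_j\partial_j\,\psi(-\ell)$, where $\partial_j$ is the holomorphic derivative if $k=\BC$. Integrating by parts $n$ times replaces $\phi$ by $x^{nm}\phi_n$, with $\phi_n$ of the same kind as $\phi$. The function $x^{nm}\psi(-\ell)$ has arbitrarily many continuous derivatives when $n$ is large. So the continuation of Tate integrals applies on any given compact subset of $\widehat T$.
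\end{proof}

\subsection{Generic uniqueness}

\begin{prp}\label{uniq}
There is a countable set $\Omega$ of characters of $k^\times$ with the following property. If $\chi_\theta\notin\Omega$ for all $\theta\in\Theta$, then an element of $\mathrm{Hom}_{H(k)}(I(\chi),\varphi)$ that vanishes on the sections with compact support in $\CO(k)$ is zero. In particular, this space then has dimension at most one.
\end{prp}

\begin{proof}
The group $H(k)$ has finitely many orbits on $\CB(k)$, and $\CO(k)$ is a single free orbit. Suppose that a nonzero equivariant functional is supported outside $\CO(k)$. By Bruhat's theory (see \cite{BZ76, KV96}), there is then a point $x\notin\CO(k)$, taken from a fixed set of orbit representatives, with the following property. Up to modulus characters and inversion, the character $\chi^{-1}\varphi$ of $S_x(k)$ occurs in a symmetric power of the complexified normal space to the orbit. When $k$ is non-archimedean, only the zeroth power is allowed.

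Unipotent elements act unipotently on these symmetric powers, and they are killed by $\chi$ and by the modulus characters. Hence $\psi\circ\ell$ is trivial on the unipotent radical of $S_x(k)$, and so $\ell$ is trivial on $S_x$. A maximal $k$-torus of $S_x$ maps isomorphically onto $T_x$. By Lemma \ref{bdry}, it has a cocharacter mapping to some $\theta\in\Theta$. Restricting the condition above to this cocharacter leaves countably many possibilities for $\chi_\theta$.
\end{proof}

\subsection{Reduction to rank one}

Let $I_\alpha(\chi)$ be the principal series of $M_\alpha(k)$. For $F\in I_\alpha(\chi)$, put $\phi_F(y):=F(x_{-\alpha}(y))$. Use the self-dual measure on $k$, and put $\od^\times t=\od t/|t|$. Define, by analytic continuation,
\[
J_{\alpha,\chi}(F):=\int_k\phi_F(y)\,\psi(-y)\od y
\]
and
\begin{equation}\label{La}
\Lambda_{\alpha,\chi}(F):=
\begin{cases}
\displaystyle\int_{k^\times}\phi_F(1-t)\,\chi_{\theta_\alpha}(t)\,|t|^{1/2}\od^\times t,&\text{if $\alpha$ is toric},\\[6pt]
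J_{\alpha,\chi}(F),&\text{otherwise}.
\end{cases}
\end{equation}
By Lemma \ref{rank1}, this is the open orbit integral for the image of $H_\alpha$ in $M_\alpha$.

For $f\in I(\chi)$ and $h\in H(k)$, define $f_h\in I_\alpha(\chi)$ by $f_h(m):=\delta_{P_\alpha}(m)^{-1/2}f(mh)$. Since $\mathrm{Lie}\,H/\mathrm{Lie}\,H_\alpha\cong\mathrm{Lie}\,G/\mathrm{Lie}\,P_\alpha$, we have $\delta_H=\delta_{P_\alpha}^{-1}$ on $H_\alpha(k)$. On a coset $\{sh:s\in H_\alpha(k)\}$, the right Haar measure of $H(k)$ induces $\delta_H(s)\od s$. Integration in stages therefore gives
\begin{equation}\label{stages}
\Lambda_\chi(f)=\int_{H_\alpha(k)\backslash H(k)}\Lambda_{\alpha,\chi}(f_h)\,\varphi(h)^{-1}\od h,
\end{equation}
where the integrand is viewed as a density on the quotient. Suppose that the support of $f$ lies over a compact subset of $H_\alpha(k)\backslash H(k)\subset(P_\alpha\backslash G)(k)$. Then \eqref{stages} is an identity of meromorphic functions on all of $\widehat T$.

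\section{Proof of Theorem \ref{main}}

\subsection{Proof of the functional equation \eqref{FE}}

Let $r_\alpha:I_\alpha(\chi)\to I_\alpha(s_\alpha\chi)$ be the intertwining operator with $J_{\alpha,s_\alpha\chi}\circ r_\alpha=J_{\alpha,\chi}$. It is the standard operator multiplied by the local coefficient \cite{Sh81}. It is holomorphic and invertible when $\chi_{\alpha^\vee}$ avoids a discrete set. Write $c_\alpha(\chi)$ for the scalar on the right-hand side of \eqref{FE}.

\begin{lem}\label{r1FE}
We have $\Lambda_{\alpha,s_\alpha\chi}\circ r_\alpha=c_\alpha(\chi)\,\Lambda_{\alpha,\chi}$.
\end{lem}

\begin{proof}
This is the definition of $r_\alpha$ if $\alpha$ is not toric. So let $\alpha$ be toric, put $\theta=\theta_\alpha$, and take $\chi$ in general position. The Kirillov function of $F\in I_\alpha(\chi)$ is
\[
\kappa_F(b):=J_{\alpha,\chi}(\theta(b^{-1})\cdot F)=\chi_\theta(b)^{-1}|b|^{1/2}\int_k\phi_F(y)\,\psi(-by)\od y .
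\]
It determines $F$, and it is preserved by $r_\alpha$.

Every $\kappa\in C_c^\infty(k^\times)$ occurs as $\kappa_F$ for some $F$ with $\phi_F$ a Schwartz function. The $\psi$-Fourier transform of $t\mapsto\phi_F(1-t)$ is then $\psi(b)\,\chi_\theta(b)\,|b|^{-1/2}\kappa(b)$. Tate's functional equation gives
\[
\gamma(\hf,\chi_\theta,\psi)\,\Lambda_{\alpha,\chi}(F)=\int_{k^\times}\kappa(b)\,\psi(b)\od^\times b .
\]
The same identity holds for $s_\alpha\chi$ and $r_\alpha F$, with the same right-hand side. Since $(s_\alpha\chi)_\theta=\chi_{\theta'_\alpha}^{-1}$, formula \eqref{tate} proves the lemma on these vectors $F$.

We can choose $\kappa$ so that the right-hand side is nonzero. For general $\chi$, the space of functionals on $I_\alpha(\chi)$ invariant under the torus $H_\alpha(k)$ has dimension at most one, by the argument of Proposition \ref{uniq}. So the lemma holds on all of $I_\alpha(\chi)$.
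\end{proof}

Let $R:I(\chi)\to I(s_\alpha\chi)$ be induced from $r_\alpha$. It does not enlarge the support of a section in $(P_\alpha\backslash G)(k)$. By \eqref{stages} and Lemma \ref{r1FE}, the equivariant functional
\[
\Lambda_{s_\alpha\chi}\circ R-c_\alpha(\chi)\,\Lambda_\chi
\]
vanishes on the sections with compact support in $\CO(k)$. By Proposition \ref{uniq} it is zero for general $\chi$, hence identically. Applying this to the transversal pair $\overline N$ shows that $R$ preserves the Jacquet integral. So $R=R_{s_\alpha}$, which proves \eqref{FE}.

\subsection{The poles}\label{sec:poles}

Let $\mathfrak P$ be the polar divisor of the meromorphic family $\Lambda_\chi$. On sections with compact support in $\CO(k)$, this family is holomorphic and nowhere zero. Thus $\Lambda_\chi$ does not vanish along any hypersurface.

We say that an irreducible hypersurface in $\widehat T$ has \emph{direction} $v\in X_*\setminus\{0\}$ if $\chi_v$ is constant on it. The direction is unique up to a scalar. For $\theta\in\Theta$, let $\mathfrak P_\theta=\mathfrak P_{-\theta}$ be the part of $\mathfrak P$ with direction $\theta$. Let $\mathfrak L_\theta$ be the polar divisor of $\oL(\hf,\chi_\theta)$. The divisors $\mathfrak L_\theta$ and $\mathfrak L_{-\theta}$ are nonzero and disjoint.

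\begin{lem}\label{dir}
Every component of $\mathfrak P$ has direction $\theta$ for some $\theta\in\Theta$.
\end{lem}

\begin{proof}
At a general point of a component, the leading Laurent coefficient of $\Lambda_\chi$ is a nonzero equivariant functional. It vanishes on the sections with compact support in $\CO(k)$. By Proposition \ref{uniq}, an open part of the component is covered by the countably many sets $\{\chi_\theta=\omega\}$ with $\theta\in\Theta$ and $\omega\in\Omega$. So the component lies in one of them.
\end{proof}

The next lemma is the key step. It finds the poles exactly in the directions of the colors. The functional equations will then carry this information to all other directions.

\begin{lem}\label{edge}
Let $\alpha$ be toric. Then $\mathfrak P_{\theta_\alpha}=\mathfrak L_{\theta_\alpha}$ and $\mathfrak P_{\theta'_\alpha}=\mathfrak L_{\theta'_\alpha}$. No other component of $\mathfrak P$ has its direction in the span of $\theta_\alpha$ and $\theta'_\alpha$.
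\end{lem}

\begin{proof}
As $H_\alpha$ is a torus, $H_\alpha\backslash H$ is affine. Its complement in $P_\alpha\backslash G$ therefore has pure codimension one. So $\CB\setminus\CB_\alpha$ is the union of the colors other than $D_\alpha$ and $D'_\alpha$.

Inside $\CB_\alpha$, the complement of $\CO$ is smooth. Also $\ell$ is regular on $\CB_\alpha$, because it factors through $H_\alpha\backslash H$. We may therefore choose $\rho:Y\to\CB$ to be an isomorphism over $\CB_\alpha$. Then every boundary component $E$, apart from the strict transforms of $D_\alpha$ and $D'_\alpha$, maps into a third color. By \eqref{vE} and Lemma \ref{colors}(1), its vector $v_E$ is outside the span of $\theta_\alpha$ and $\theta'_\alpha$.

For the two strict transforms, $v_E$ is $\theta_\alpha$ or $\theta'_\alpha$. Formulas \eqref{La}, \eqref{stages} and \eqref{infty} show that $c_E=\frac12$ for both. Proposition \ref{cont} now gives the last assertion, as well as $\mathfrak P_{\theta_\alpha}\le\mathfrak L_{\theta_\alpha}$ and $\mathfrak P_{\theta'_\alpha}\le\mathfrak L_{\theta'_\alpha}$. Finally, take $f$ supported near a $k$-point of $D_\alpha\cap\CB_\alpha$ or $D'_\alpha\cap\CB_\alpha$. Then \eqref{local} is the Tate integral of an arbitrary test function supported near $0$, so all these poles occur.
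\end{proof}

By Lemma \ref{colors}(2), $R_{s_\alpha}$ is holomorphic and invertible at a general point of any hypersurface with direction in $\Theta$. Call $\theta\in\Theta$ \emph{$\alpha$-special} if $\alpha$ is toric and $\theta\in\{\pm\theta_\alpha,\pm\theta'_\alpha\}$. The $\alpha$-special elements are permuted by $s_\alpha$. The functional equation \eqref{FE} shows that
\begin{equation}\label{move}
\mathfrak P_{s_\alpha\theta}=s_\alpha\mathfrak P_\theta\qquad\text{if $\theta$ is not $\alpha$-special.}
\end{equation}

Call $\theta\in\Theta$ \emph{good} if there is a sign $\epsilon$ such that
\[
\epsilon\theta\in\CC\qquad\text{and}\qquad\mathfrak P_\theta=\mathfrak L_{\epsilon\theta}.
\]
All $\alpha$-special elements are good, by Lemma \ref{edge}. We claim that if $\theta$ is good, then so is $s_\alpha\theta$. We may assume that $\theta$ is not $\alpha$-special, and that $\epsilon=1$. By \eqref{move}, $\mathfrak P_{s_\alpha\theta}=\mathfrak L_{s_\alpha\theta}$. In particular $s_\alpha\theta$ is the direction of a pole, so it lies in $\CC\cup(-\CC)$ by Proposition \ref{cont}.

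Next, $\theta$ has a positive coefficient on some color that does not meet $\CB_\alpha$. If $\alpha$ is toric, this follows from Lemma \ref{edge}. If not, it holds because $\theta$ is not a multiple of $\alpha^\vee$. By Lemma \ref{rank1}, the element $s_\alpha\theta=\theta-\langle\alpha,\theta\rangle\alpha^\vee$ has the same coefficient on that color. Hence $s_\alpha\theta\in\CC$, and the claim is proved.

It follows that every element of $\Theta$ is good. Since $\CC\cap(-\CC)=\{0\}$, this proves part (1) of Theorem \ref{main}. Together with Lemma \ref{dir}, it gives
\[
\mathfrak P=\sum_{\theta\in\Theta^+}\mathfrak L_\theta ,
\]
which proves part (2). We have also shown that
\begin{equation}\label{flip}
s_\alpha\Theta^+=
\begin{cases}
\bigl(\Theta^+\setminus\{\theta_\alpha,\theta'_\alpha\}\bigr)\cup\{-\theta_\alpha,-\theta'_\alpha\},&\text{if $\alpha$ is toric},\\
\Theta^+,&\text{otherwise}.
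\end{cases}
\end{equation}

\subsection{End of the proof}

Let $\gamma_w(\chi)$ denote the product in \eqref{FEw}. By \eqref{tate}, we have $\gamma(\hf,\chi_\theta,\psi)\,\gamma(\hf,\chi_{-\theta},\psi)=\chi_\theta(-1)$. Considering each pair $\pm\theta$ separately, we find that
\[
\gamma_{w_1}(w_2\chi)\,\gamma_{w_2}(\chi)=\chi_v(-1)\,\gamma_{w_1w_2}(\chi)
\]
for some $v\in X_*$ independent of $\chi$. For simple reflections, \eqref{FEw} follows from \eqref{FE} and \eqref{flip}. Since $R_{w_1w_2}=R_{w_1}R_{w_2}$, it holds for all $w$. This proves part (3).

For part (4), we may assume that $\chi$ is positive and that $f$ is the standard section equal to $1$ on the maximal compact subgroup. Choose $\lambda\in X^*$ positive on all the $\theta_D$. The integral $\Lambda_{\chi|\lambda|^s}(f)$ has the form $\int a^s\od\mu$, with $\mu$ a positive measure and $a$ a bounded positive function. By part (2), it continues holomorphically to a neighborhood of $[0,\infty)$. By Landau's theorem, its abscissa of convergence is negative. This completes the proof of Theorem \ref{main}.

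\section{Proof of Theorems \ref{polar} and \ref{CPR}}

\subsection{Proof of Theorem \ref{polar}}

The labelling is possible because $\theta'_\alpha=-s_\alpha\theta_\alpha$. Put $\Xi:=\Theta_1\setminus\Theta^+$, and let $m(\chi)$ be the product in \eqref{mod}. If $\alpha$ is not toric, then $s_\alpha\Xi=\Xi$ by \eqref{flip}. If $\alpha$ is toric, then $s_\alpha\Xi$ is obtained from $\Xi$ by replacing $-\theta'_\alpha$ with $\theta_\alpha$. In both cases \eqref{tate} gives $m(s_\alpha\chi)=c_\alpha(\chi)\,m(\chi)$. By \eqref{FE}, the family $\oZ_\chi$ is invariant under $W$.

Since $\Theta^+=(\Theta_1\cap\Theta^+)\sqcup(-\Xi)$, we have
\[
\frac{\oZ_\chi}{\prod_{\theta\in\Theta_1}\oL(\hf,\chi_\theta)}
=\frac{\Lambda^\circ_\chi}{\prod_{\theta\in\Xi}\varepsilon(\hf,\chi_\theta,\psi)} .
\]
The remaining assertions now follow from Theorem \ref{main}(2).

\subsection{Proof of Theorem \ref{CPR}}

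By \eqref{pair}, the integral \eqref{II} equals
\[
\int_{H(k)}\int_{H(k)}f(h'h)\,f'(h')\,\varphi(h)^{-1}\od h'\od h .
\]
The substitution $h\mapsto h'^{-1}h$ produces the factor $\varphi(h')\,\delta_H(h')^{-1}=\overline{\varphi(h')}^{\,-1}$. So the double integral is $\Lambda_\chi(f)\,\overline\Lambda_{\chi^{-1}}(f')$. Absolute convergence is clear in case (a), and follows from Theorem \ref{main}(4) in case (b). The uniqueness follows from Proposition \ref{uniq}, applied in each variable. This proves part (1).

Let $k$ be non-archimedean, and fix a component of $\widehat T$. When $\overline N_0$ is small, every $h\in H(k)\cap B(k)\overline N_0$ has the form $h=bu$ with $h$ and $b$ close to $1$. Then $\varphi(h)=\chi\delta_B^{1/2}(b)=1$, and $h\mapsto u$ is a measure-preserving bijection onto $\overline N_0$. Hence $\Lambda_\chi(e_\chi)=1$, and likewise $\overline\Lambda_{\chi^*}(e_{\chi^*})=1$.

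By \eqref{FEw} and \eqref{tate}, $\overline\Lambda_{\chi^{-1}}(e^\vee_\chi)$ is the product of a sign $\chi(t)$ and
\[
\prod_{\theta\in\Theta^+,\ w_0\theta\notin\Theta^+}\gamma(\hf,\chi^*_\theta,\psi).
\]
Here $\chi^*_\theta=\chi_{-w_0\theta}$, and the index set $\Theta^+\cap(-w_0\Theta^+)$ is stable under $-w_0$. This gives the first formula in part (2), and \eqref{cpr} follows from the definition of $\gamma$. The assertion about reductive $H$ follows from Lemma \ref{colors}(4).

\section{Proof of Theorem \ref{sph}}

Keep the assumptions of Theorem \ref{sph}. Let $f_\chi\in I(\chi)$ be the $K$-fixed vector with $f_\chi(1)=1$. We will show that a suitable normalization of $\Lambda_\chi(f_\chi)$ is an entire function with no zeros and of moderate order, hence an exponential.

\subsection{The spherical vector is a test vector}

Let $\mathbf G$ and $\mathbf H$ be the complexifications of the real algebraic groups $G(k)$ and $H(k)$. The pair $(\mathbf G,\mathbf H)$ is either $(G,H)$ over $\BC$ or the product of this pair with its conjugate. So Section \ref{sec:geo} applies to it. Let $\sigma$ be the complexified Cartan involution. Then $\mathbf K:=\mathbf G^\sigma$ and $\mathbf H^\sigma$ are the complexifications of $K$ and $K\cap H(k)$. We use Gothic letters for the complexified Lie algebras. Let $\mathfrak q,\mathfrak p\subset\mathfrak g^*$ be the annihilators of $\mathfrak h$ and $\mathfrak k$.

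\begin{lem}\label{chev}
The restriction map $\BC[\mathfrak g^*]^{\mathbf G}\to\BC[\mathfrak q\cap\mathfrak p]^{\mathbf H^\sigma}$ is surjective.
\end{lem}

\begin{proof}
We have $\mathfrak g=\mathfrak b\oplus\mathfrak h$. So each $\tau\in\mathfrak t^*$, viewed as a character of $\mathfrak b$, extends uniquely to an element $\xi_\tau\in\mathfrak q$. It has the same image as $\tau$ in $\mathfrak g^*\git\mathbf G$.

Call $\tau$ general if it is regular and nonzero on the set $\Theta$ of $(\mathbf G,\mathbf H)$. Let $\tau$ be general, and let $\xi\in\mathfrak q$ be conjugate to $\tau$. There is a point $x$ of the flag variety such that $\xi$ restricts to $\tau$ on the corresponding Borel subalgebra. Since $\xi$ kills $\mathfrak h$, the form $\tau$ kills $\mathrm{Lie}\,T_x$. By Lemma \ref{bdry}, $x$ lies in the open orbit, and so $\xi\in\mathbf H\cdot\xi_\tau$. The stabilizer of $\xi_\tau$ in $\mathbf G$ lies in the Borel subgroup, so it meets $\mathbf H$ trivially. Thus the general fiber of $\mathfrak q\to\mathfrak g^*\git\mathbf G$ is a single free $\mathbf H$-orbit. The morphism $\mathfrak q\git\mathbf H\to\mathfrak g^*\git\mathbf G$ is therefore birational and surjective. Since both varieties are affine and the target is normal, it is an isomorphism.

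Put $\mathfrak a^*:=X^*\otimes\BR$. As $G$ is split over $k$, the variety $\mathfrak p\git\mathbf K=\mathfrak a^*_\BC/W$ is a smooth closed subvariety of $\mathfrak g^*\git\mathbf G$, and it contains images of general elements $\tau$. It suffices to prove that
\[
\pi:(\mathfrak q\cap\mathfrak p)\git\mathbf H^\sigma\to\mathfrak p\git\mathbf K
\]
is finite, dominant and generically injective.

Luna's theorem \cite{Lu75} states that $X^L\git N_\Gamma(L)\to X\git\Gamma$ is finite, for reductive groups $L\subset\Gamma$ acting on an affine variety $X$. Apply it to $\Gamma=\mathbf H\rtimes\langle\sigma\rangle$, $L=\langle\sigma\rangle$ and $X=\mathfrak q$, where $\sigma$ acts on $\mathfrak q$ by $-\sigma$. By what we proved above, $\pi$ is finite.

Let $\lambda\in X^*$ be positive on all the $\theta_D$. Then $F_\lambda$ is regular on $G$, and $|F_\lambda|$ has a positive maximum on $K$ at some point $g$. The linear form
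\[
X\mapsto\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\log|F_\lambda(g\exp tX)|
\]
kills $\mathfrak k$ and $\mathfrak h$, and it restricts to $-\mathrm d\log|\lambda|$ on $\mathrm{Ad}(g^{-1})\mathfrak b$. So the image of $\pi$ contains the class of $-\lambda$. These classes are Zariski dense, and hence $\pi$ is dominant.

Finally, let $\xi,\xi'\in\mathfrak q\cap\mathfrak p$ have the same general image. Then $\xi'=h\cdot\xi$ for a unique $h\in\mathbf H$. Applying $-\sigma$ gives $\xi'=\sigma(h)\cdot\xi$, so $h\in\mathbf H^\sigma$.
\end{proof}

The following argument is modelled on uniqueness proofs for Shintani functions (compare \cite{MS96}).

\begin{lem}\label{test}
Suppose that $\chi$ is unramified and $\Re(\chi_{\beta^\vee})>-1$ for all positive roots $\beta$. If $\mu\in\mathrm{Hom}_{H(k)}(I(\chi),\BC)$ and $\mu(f_\chi)=0$, then $\mu=0$.
\end{lem}

\begin{proof}
By Kostant's theorem \cite{Ko69}, $U(\mathfrak g)f_\chi$ is dense in $I(\chi)$ in this range. We prove that $\mu(uf_\chi)=0$ by induction on the degree $d$ of $u\in U(\mathfrak g)$. Averaging $u$ over $K\cap H(k)$ does not change $\mu(uf_\chi)$, so we may assume that $u$ is $\mathbf H^\sigma$-invariant.

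By Lemma \ref{chev}, there is a central element $z$ of degree at most $d$ whose symbol of degree $d$ agrees with that of $u$ on $\mathfrak q\cap\mathfrak p$. The ideal of $\mathfrak q\cap\mathfrak p$ is generated by $\mathfrak h+\mathfrak k$. Hence
\[
u-z\in\mathfrak h\,U(\mathfrak g)+U(\mathfrak g)\,\mathfrak k+U_{d-1}(\mathfrak g).
\]
Since $z$ acts by a scalar, the induction is complete.
\end{proof}

\subsection{An entire function without zeros}

Identify the unramified characters with $\mathfrak a_\BC^*$, and put
\[
A(\chi):=\Lambda^\circ_\chi(f_\chi)\prod_{\beta>0}\oL(1,\chi_{\beta^\vee}).
\]
Write $\doteq$ for equality up to the exponential of an affine function of $\chi$. The local coefficient of a simple root is $\doteq\gamma(0,\chi_{\alpha^\vee},\psi)$. Together with the Gindikin--Karpelevich formula, this gives
\[
R_{s_\alpha}f_\chi\doteq\frac{\oL(1,\chi_{\alpha^\vee}^{-1})}{\oL(1,\chi_{\alpha^\vee})}\,f_{s_\alpha\chi}.
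\]
By \eqref{FE} and \eqref{flip}, we have $\Lambda^\circ_{s_\alpha\chi}\circ R_{s_\alpha}\doteq\Lambda^\circ_\chi$. Hence
\begin{equation}\label{Ainv}
A(w\chi)\doteq A(\chi),\qquad w\in W.
\end{equation}

The function $A$ is holomorphic in the region of Lemma \ref{test}. If it had a zero there, it would vanish along a hypersurface. By Lemma \ref{test}, so would $\Lambda^\circ_\chi$, contrary to Theorem \ref{main}(2). The $W$-translates of this region cover $\mathfrak a^*_\BC$. By \eqref{Ainv}, $A$ is therefore entire and has no zeros.

\subsection{The growth estimate}

Fix a Euclidean form $(\cdot,\cdot)$ on $\mathfrak a^*$, and extend it bilinearly to $\mathfrak a^*_\BC$. Write $\|\cdot\|$ for the associated Hermitian norm. Let $U\subset\mathfrak a^*$ be the sum of $\CC^*$ and a small open ball centered at $0$.

By Theorem \ref{main}(4), the integral $\Lambda_\chi(f_\chi)$ converges absolutely for $\Re(\chi)\in U$. It is $O(e^{C\|\chi\|})$ there, because the functions $F_\lambda$, for $\lambda$ in a finite generating set of $\CC^*$, are bounded on $K$. The positive coroots lie in $\CC$, so the factors $\oL(1,\chi_{\beta^\vee})$ stay away from their poles. Stirling's formula and \eqref{Ainv} give
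\begin{equation}\label{grow}
\log|A(\chi)|\le C\,(1+\|\chi\|)^{3/2}\qquad\text{for }\Re(\chi)\in W\cdot U .
\end{equation}

The convex hull of $W\cdot\CC^*$ is all of $\mathfrak a^*$. Otherwise there would be a nonzero vector in $\bigcap_ww\CC$. Its average over $W$ would be a nonzero $W$-invariant element of the pointed cone $\CC$, which contradicts $-w_0\CC=\CC$.

For $r\ge1$, let $U_r$ be the intersection of $W\cdot U$ with the open ball of radius $r$. It is open and star-shaped, and its convex hull contains the ball of radius $\delta r$ for a fixed $\delta>0$. By \eqref{grow}, the function $A(\chi)e^{(\chi,\chi)}$ is bounded by $e^{C'r^2}$ on the tube over $U_r$. A holomorphic function on a connected tube takes no new values on the convex hull. This follows from Bochner's theorem \cite[Theorem 2.5.10]{H90}, applied to the reciprocal of the function minus a constant. So the same bound holds for $\|\Re(\chi)\|<\delta r$. Therefore
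\[
\log|A(\chi)|\le C''(1+\|\chi\|)^2\qquad\text{on }\mathfrak a^*_\BC .
\]

It follows that $A=e^Q$ for a polynomial $Q$ of degree at most two. We can take $Q$ real, since $A$ is positive for small real $\chi$. Let $Q_2$ be its quadratic part. On imaginary rays, \eqref{grow} gives $Q_2\ge0$ on $\mathfrak a^*$. On real rays, it gives $Q_2\le0$ on $\CC^*$, which has nonempty interior. Hence $Q_2=0$, and $A(\chi)A(\chi^{-1})$ is a positive constant.

Finally, $\langle h\cdot f_\chi,f_{\chi^{-1}}\rangle$ is a positive multiple of $\omega_\chi(h)$, by a factor independent of $\chi$. By Theorem \ref{CPR}(1), its integral over $H(k)$ is
\[
\Lambda_\chi(f_\chi)\,\Lambda_{\chi^{-1}}(f_{\chi^{-1}})
=A(\chi)A(\chi^{-1})\cdot\frac{\prod_{\theta\in\Theta}\oL(\hf,\chi_\theta)}{\prod_\beta\oL(1,\chi_{\beta^\vee})}.
\]
This proves Theorem \ref{sph}.

\section{Examples}\label{sec:ex}

To apply the theorems, one only has to find the one-dimensional groups $H_\alpha$. We write $\epsilon_i$ for the standard cocharacters of a general linear group, and $\alpha_i$ for the simple root between the positions $i$ and $i+1$.

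\subsection{The exterior square}

Let $m=2n\ge4$ and $G=\GL_m\times\BG_m$, with the lower triangular Borel subgroup as in \cite{JLST}. Consider the elements
\[
\left(\begin{bmatrix}g&Xg\\0&g\end{bmatrix},\ \det g\right),\qquad (1,\dots,1)\,g=(1,\dots,1),
\]
with $\ell=\operatorname{tr}X$. Let $H$ be the conjugate of this group by $\mathrm{diag}(1_n,w_n)$, where $w_n$ is the antidiagonal permutation matrix. Condition (T1) is recorded in \cite{JLST}, and (T2) is clear.

For $\alpha_n$, the group $H_\alpha$ is given by $g=1$ and $X$ a multiple of the matrix unit $E_{nn}$. So $\ell$ is nontrivial on it. For $\alpha_i$ and $\alpha_{m-i}$ with $i<n$, it is given by $X=0$ and by those $g$ which scale one of the basis vectors $u_i,u_{i+1}$, fix their sum, and fix the other basis vectors. Hence (T3) holds. The colors of the toric roots have cocharacters
\[
\epsilon_i+\epsilon_j+z\quad(i+j=m+1),\qquad -(\epsilon_i+\epsilon_j+z)\quad(i+j=m),
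\]
where $i<j$ and $z$ is the cocharacter of the factor $\BG_m$.

The linear form $\epsilon_i\mapsto i$, $z\mapsto-m-\frac12$ is positive on the cocharacters of all colors. Take $\Theta_1=\{\epsilon_i+\epsilon_j+z: i<j\}$. By Theorem \ref{main}(1), the set $\Theta_1\setminus\Theta^+$ is cut out by $i+j\le m$. For $\chi=(\xi_1,\dots,\xi_m,\eta^{-1}|\cdot|^{s-1/2})$, the product in \eqref{mod} is
\[
\prod_{i<j,\ i+j\le m}\gamma(s,\xi_i\xi_j\eta^{-1},\psi),
\]
in agreement with \cite{JLST}.

\subsection{The exterior cube}

Let $G=\PGL_6$. Let $H$ be the Ginzburg--Rallis subgroup, generated by the diagonal $\PGL_2$ and the lower block unipotent matrices of type $(2,2,2)$. Put $\ell=\operatorname{tr}X_{21}+\operatorname{tr}X_{32}$, where $X_{21}$ and $X_{32}$ are the subdiagonal blocks. Let $B$ be the group of upper block triangular matrices whose diagonal blocks preserve three distinct lines $p_1,p_2,p_3\subset k^2$. Then (T1) and (T2) hold.

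For $\alpha_2$, the group $H_\alpha$ consists of the $X_{21}$ that kill $p_1$ and have image in $p_2$. The trace is nontrivial on it because $p_1\ne p_2$. The same holds for $\alpha_4$. For $\alpha_1$, it is the torus of $\PGL_2$ fixing $p_2$ and $p_3$, and similarly for $\alpha_3$ and $\alpha_5$. So (T3) holds, and the five colors have cocharacters
\[
\epsilon_1+\epsilon_3+\epsilon_6,\quad \epsilon_1+\epsilon_4+\epsilon_5,\quad \epsilon_2+\epsilon_3+\epsilon_5,\quad \alpha_2^\vee,\quad \alpha_4^\vee .
\]
The linear form $\epsilon_i\mapsto\frac72-i$ is positive on all of them. Thus $\Theta$ is the set of weights of $\wedge^3\BC^6$, and
\[
\Theta^+=\{\epsilon_a+\epsilon_b+\epsilon_c:\ a<b<c,\ a+b+c\le10\}=-w_0\Theta^+ .
\]
Over every local field of characteristic zero, the exact denominator of the open orbit integral is therefore the product of the ten factors $\oL(\hf,\chi_a\chi_b\chi_c)$ with $a<b<c$ and $a+b+c\le10$. Formula \eqref{cpr} gives the modifying factor for the central exterior cube value.

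\subsection{Further examples}

The groups $H_\alpha$ are computed in \cite{KMS03} for the split orthogonal Gross--Prasad periods, and in \cite{WZ23} for the strongly tempered models considered there. Among the latter are the reductive pairs
\[
(\GL_4\times\GL_2,\ \GL_2\times\GL_2)\qquad\text{and}\qquad(\mathrm{GSp}_6\times\mathrm{GSp}_4,\ \mathrm{G}(\mathrm{Sp}_4\times\mathrm{Sp}_2)),
\]
taken modulo the common center. Theorem \ref{sph} applies to both. For the first, $\Theta$ is the set of weights of $(\wedge^2\otimes\mathrm{std}_2)\oplus\mathrm{std}_4\oplus\mathrm{std}_4^\vee$.

\end{document}
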